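# Coded Caching with Square-Root Subpacketization: Coded Caches instead of Copied Packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In coded caching, a server holding $N$ files serves $K$ users with one broadcast, after each user has stored data amounting to a fraction $\mu$ of the library. The *rate* $R$ is the length of the broadcast, measured in files. Known schemes of small rate cut each file into many packets, and the number $F$ of packets, the *subpacketization*, is the main obstacle to using them. The smallest subpacketization known to give rate $K^{o(1)}$ is about $K$. It cannot be lowered further if users store copies of the same packets of every file.

We prove that caches holding coded packets achieve rate $K^{o(1)}$ with subpacketization $\sqrt K$. More generally, for fixed $\mu$ and every $F$ we achieve
$$R=K^{o(1)}\max\{1,\sqrt K/F\}.$$
This tradeoff is optimal among linear schemes in which the way a user combines the broadcast symbols depends only on the user and its own request. Our tool is a matrix code, which we construct from differential operators; the PIR codes of Fazeli, Vardy, and Yaakobi give diagonal examples of such codes. A second construction approaches the Maddah-Ali–Niesen rate at every cache size with subpacketization $K^{O(\log\log K)}$. It also gives conditional disclosure of secrets at constant rate for secrets of quasi-polynomial length.

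## I. Introduction

Coded caching uses storage at the receivers to shorten a broadcast. In the model of Maddah-Ali and Niesen [10], the users fill their caches before they know what they will need. Each then requests a file, and the server sends one message to all of them. Sending the missing parts separately has rate $K(1-\mu)$. The scheme of [10] has rate
$$\frac{K(1-\mu)}{1+K\mu}<\frac{1-\mu}{\mu},$$
which stays bounded as $K$ grows. For $N\ge K$, this is optimal when the caches hold uncoded packets [16], [18].

That scheme cuts each file into $\binom{K}{K\mu}$ packets. Shanmugam et al. [12] drew attention to this cost, and a long line of work has tried to reduce it. Placement delivery arrays [17] lowered the constant in the exponent. Shangguan, Zhang, and Ge [11] obtained constant rate with subpacketization exponential in a fractional power of $K$. Shanmugam, Tulino, and Dimakis [13] used the graphs of Alon, Moitra, and Sudakov [1] to reach $F=K$ with rate $K^\epsilon$, for any $\epsilon>0$. The best tradeoff between $R$ and $F$ has remained open.

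In all of these schemes a cache holds copies of packets, in the same positions for every file. Some position is then missing from $(1-\mu)K$ caches, which forces $RF\ge(1-\mu)K$. So the result of [13] is essentially the last word for such caches. *Can the broadcast be much shorter than one packet per user, and if so, how short can it be?*

We show that $K^{1/2+o(1)}$ packets are enough, even when each file has $\sqrt K$ packets and all the requests are different.

### A. Our Contributions

Our codes are related to the work of Fazeli, Vardy, and Yaakobi [5] on private information retrieval (PIR). They replace $k$ replicas of a database by a code in which every message symbol has $k$ disjoint recovery sets. Linearity then lets each recovery set stand in for a replica.

Write a codeword of such a code along the diagonal of a matrix. Disjointness says that, for each message symbol $u_i$, this matrix can be compressed to $u_i$ times the $k\times k$ identity. Our codes have the same property, but the matrix may be arbitrary. We call a code with this property a *matrix PIR code*. Every such code gives a caching scheme with one user per message symbol (Theorem 4).

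A diagonal matrix with $F$ rows holds at most $F$ message symbols, while a general one has room for $F^2$. Our main construction uses nearly all of this room. We obtain three results.

1. For every $\epsilon>0$ and every $F$, rate $K^\epsilon\max\{1,\sqrt K/F\}$ is achievable with a polynomially small cache fraction (Theorem 8).
2. Up to the factor $K^\epsilon$, this is optimal for every fixed cache fraction among *local* linear schemes, a class that includes all placement delivery arrays (Corollary 11).
3. For every $\mu$ and $\epsilon$, rate $(1-\mu)/\mu+\epsilon$ is achievable with $F=K^{O(\log\log K)}$ (Theorem 9).

We do not decide whether constant rate is possible with polynomial subpacketization, and our lower bound does not cover nonlinear or non-local schemes. The results are asymptotic, and the constants in the first are very large.

### B. Related Work

Coded caches were used in [3], [15] to lower the rate when the caches are small. Cheng, Li, Tang, and Wei [4] describe linear schemes by rank conditions on caching, coding, and decoding matrices. Our definition of a matrix PIR code is essentially a form of those conditions. We know of no earlier scheme for $N\ge K$ and fixed $\mu$ that achieves rate $K^{o(1)}$ with $F\le K^{1-\Omega(1)}$.

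The amplification in Section IV-A takes a tensor power and discards atypical weights. This device is familiar from degenerations in fast matrix multiplication [14], and concentration of measure plays a similar role in [1]. The new ingredient is the family of operators being amplified.

Section IV-B adapts the nearly orthogonal vectors and slabs that Fischer et al. [6] and Goel, Kapralov, and Khanna [8] used to build Ruzsa–Szemerédi graphs. Through the correspondence in [13], the graphs of [8] already imply rate $1$ with subpacketization $K^{O(\log\log K)}$ for $\mu>1/2$. Our addition there is a coded delivery that reaches the whole curve $(1-\mu)/\mu$.

### C. Organization

Section II describes the model. Section III defines matrix PIR codes and turns them into caching schemes. Section IV contains the two constructions, and Section V the lower bounds. Section VI treats conditional disclosure of secrets, and Section VII lists open problems.

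## II. Definitions and Preliminaries

We write $[n]=\{1,\dots,n\}$ and let $\mathbb F$ be a finite field. We use Hoeffding's inequality in the following form. Suppose that each of $L$ independent random variables takes values in an interval of length $c$. Then their sum deviates from its mean by at least $t$ in a given direction with probability at most $\exp(-2t^2/(Lc^2))$.

**Definition 1.** A **caching scheme** with $K$ users, $N$ files, subpacketization $F$, cache fraction $\mu$, and rate $R$ acts on a library $W=(W_1,\dots,W_N)$, where $W_a\in\mathbb F^F$. It has three steps.

1. Each user stores at most $\mu NF$ symbols computed from $W$.
2. A request vector $\mathbf d\in[N]^K$ becomes public, and the server broadcasts $RF$ symbols computed from $W$ and $\mathbf d$.
3. User $i$ computes $W_{d_i}$ from its cache, the broadcast, and $\mathbf d$.

The scheme must succeed for every $W$ and every $\mathbf d$.

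**Definition 2.** A scheme is **linear** if each cache is a linear function of $W$, and the broadcast is $Y_{\mathbf d}W$ for a matrix $Y_{\mathbf d}$. A linear scheme is **local** if there are matrices $B_{i,a}$, for $i\in[K]$ and $a\in[N]$, such that for every $i$ and $\mathbf d$ the difference
$$W_{d_i}-B_{i,d_i}Y_{\mathbf d}W$$
is a linear function of the cache of user $i$. That function may depend on all of $\mathbf d$.

A local scheme may code across files, and its encoder may use the requests in any way. Placement delivery arrays are local, since each user reads a fixed set of broadcast packets. The next example shows how recovery sets enter.

**Example 1.** In the binary code $(u_1,u_2)\mapsto(u_1,u_2,u_1+u_2)$, the symbol $u_1$ has recovery sets $\{1\}$ and $\{2,3\}$, and $u_2$ has recovery sets $\{2\}$ and $\{1,3\}$. Take two users and files with three packets. From each file $(w_1,w_2,w_3)$, the first user stores $w_2+w_3$ and the second stores $w_1+w_3$.

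If they request files $\mathbf a$ and $\mathbf b$, the server sends $(a_1,\ b_2,\ a_3+b_3)$. The first user sums the broadcast over its two recovery sets and gets $a_1$ and $a_3+(b_2+b_3)$. Its cache cancels $b_2+b_3$ and then supplies $a_2$. The second user is symmetric. Thus $\mu=1/3$ and $R=1$. ∎

## III. Caching Schemes from Matrix PIR Codes

**Definition 3.** Let $A_1,\dots,A_s$ be $T\times F$ matrices over $\mathbb F$, and encode $\mathbf u\in\mathbb F^s$ as $A(\mathbf u)=\sum_j u_jA_j$. This is a $[T\times F,s]$ **matrix PIR code of order $k$** if for every $i\in[s]$ there are matrices $B_i\in\mathbb F^{k\times T}$ and $V_i\in\mathbb F^{F\times k}$ such that
$$B_i\,A(\mathbf u)\,V_i=u_iI_k\qquad\text{for all }\mathbf u .$$

**Example 2.** Let $G$ generate an $[m,s]$ $k$-server PIR code in the sense of [5], and put $A(\mathbf u)=\operatorname{diag}(\mathbf uG)$. Let the rows of $B_i$ be the indicator vectors of the $k$ recovery sets of $u_i$, and let $V_i=B_i^{\mathsf T}$. The diagonal entries of $B_iA(\mathbf u)V_i$ equal $u_i$ because the sets recover $u_i$. The other entries vanish because the sets are disjoint. ∎

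As in the emulation theorem of [5], we now apply the code to blocks of data and decode by linearity.

**Theorem 4.** *A $[T\times F,s]$ matrix PIR code of order $k$ gives, for every $K\le s$ and every $N$, a local linear caching scheme with subpacketization $F$, cache fraction $1-k/F$, and rate $T/F$.*

*Proof.* Since $B_iA_iV_i=I_k$, the matrix $V_i$ has rank $k$. Let $C_i$ be an $(F-k)\times F$ matrix whose kernel is the column space of $V_i$. User $i$ stores $C_iW_a$ for every $a\in[N]$. The server broadcasts
$$X=\sum_{j=1}^K A_jW_{d_j}.$$

For $j\ne i$ we have $B_iA_jV_i=0$, so $B_iA_j=M_{ij}C_i$ for some matrix $M_{ij}$. Likewise $(I_F-V_iB_iA_i)V_i=0$, so $I_F-V_iB_iA_i=M_{ii}C_i$ for some $M_{ii}$. Therefore
$$W_{d_i}=V_iB_iX+M_{ii}C_iW_{d_i}-\sum_{j\ne i}V_iM_{ij}C_iW_{d_j}.$$
The first term applies a fixed matrix to the broadcast. The remaining terms are linear in the cache. ∎

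The following criterion will be used for both constructions.

**Lemma 5.** *Suppose that for each $i\in[s]$ there are a $k$-dimensional subspace $\mathcal V_i\subseteq\mathbb F^F$ and a linear map $\Psi_i$ on $\mathbb F^T$ with two properties:*

- *$\Psi_iA_j$ vanishes on $\mathcal V_i$ for every $j\ne i$;*
- *$\Psi_iA_i$ is injective on $\mathcal V_i$.*

*Then $A_1,\dots,A_s$ form a matrix PIR code of order $k$.*

*Proof.* Let the columns of $V_i$ be a basis of $\mathcal V_i$. Take $B_i$ to be $\Psi_i$ followed by a left inverse of $\Psi_iA_iV_i$. ∎

## IV. Constructions of Matrix PIR Codes

### A. The Differential Construction

We want $k$ close to $F$, $T$ not much larger than $F$, and $s$ close to $F^2$. Multiplying polynomials by a fixed polynomial gives only about $F$ independent operators. Differentiating first and then multiplying gives about $F^2$. We begin with a family of such operators of constant size, in which each operator is separated from the others only by a leading term. A tensor power then makes the separation complete.

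Fix an integer $n\ge4$ and put
$$\sigma=n^{4n},\qquad e=n\sigma,\qquad D=n^2e .$$
Let $q>D$ be a prime, and let $S\subseteq\mathbb F_q$ have size $\sigma$. Let $\mathcal P$ be the space of polynomials over $\mathbb F_q$ in $z_1,\dots,z_n$ of total degree at most $D$. Its dimension is $F_0=\binom{D+n}{n}$.

A *label* is a pair $\kappa=(p,\xi)\in S^n\times S^{n-1}$, so there are $\sigma^{2n-1}$ labels. Define
$$f_p(z)=\prod_{i=1}^{n}\ \prod_{c\in S\setminus\{p_i\}}(z_i-c),$$
$$g_\xi(\zeta)=\zeta_n^{\,e-(n-1)(\sigma-1)}\prod_{i=1}^{n-1}\ \prod_{c\in S\setminus\{\xi_i\}}(\zeta_i-c\,\zeta_n).$$
Then $\deg f_p\le e$, and $g_\xi$ is homogeneous of degree $e$. For any two labels,
$$f_{p'}(p)\,g_{\xi'}(\xi,1)\ne0\quad\Longleftrightarrow\quad(p',\xi')=(p,\xi).\tag{1}$$

The operator
$$\Delta_\kappa P=f_p\cdot g_\xi(\partial_{z_1},\dots,\partial_{z_n})P$$
maps $\mathcal P$ into itself. Define $\Lambda_\kappa:\mathcal P\to\mathcal P\oplus\mathcal P$ by $\Lambda_\kappa P=(\Delta_\kappa P,\ P)$.

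Let $\mathcal I$ be the set of exponent vectors $\alpha\in\mathbb Z_{\ge0}^n$ with $|\alpha|=\sum_i\alpha_i\le D$. The *weight* of $\alpha$ is $\nu(\alpha)=|\alpha|+\alpha_n$, which lies in $[0,2D]$. Call $\alpha$ *active* if $\alpha_n\ge e$. The fraction of active vectors is
$$\frac{\binom{D-e+n}{n}}{\binom{D+n}{n}}\ \ge\ \Bigl(1-\frac eD\Bigr)^n\ \ge\ 1-\frac1n .\tag{2}$$

**Lemma 6.** *For each label $\kappa$ there are a basis $(v_{\kappa,\alpha})_{\alpha\in\mathcal I}$ of $\mathcal P$ and linear functionals $(\psi_{\kappa,\alpha})_{\alpha\in\mathcal I}$ on $\mathcal P\oplus\mathcal P$ such that the numbers*
$$m(\kappa,\kappa';\alpha,\beta)=\psi_{\kappa,\alpha}\bigl(\Lambda_{\kappa'}v_{\kappa,\beta}\bigr)$$
*satisfy the following:*

(a) *$m(\kappa,\kappa';\alpha,\beta)=0$ unless $\beta=\alpha$ or $\nu(\beta)<\nu(\alpha)$;*

(b) *$m(\kappa,\kappa;\alpha,\alpha)\ne0$;*

(c) *$m(\kappa,\kappa';\alpha,\alpha)=0$ if $\kappa'\ne\kappa$ and $\alpha$ is active.*

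*Proof.* Let $\kappa=(p,\xi)$, and introduce the affine coordinates
$$y_i=z_i-p_i\quad(i<n),\qquad y_n=z_n-p_n+\sum_{i<n}\xi_i(z_i-p_i).$$
The monomials $v_{\kappa,\alpha}=y^\alpha$ form a basis of $\mathcal P$. We give $y^\alpha$ the weight $\nu(\alpha)$.

Let $\kappa'=(p',\xi')$. By the chain rule, $\partial_{z_i}=\partial_{y_i}+\xi_i\partial_{y_n}$ for $i<n$, and $\partial_{z_n}=\partial_{y_n}$. Hence
$$g_{\xi'}(\partial_z)=g_{\xi'}(\xi,1)\,\partial_{y_n}^e+\sum_{|\gamma|=e,\ \gamma_n<e}c_\gamma\,\partial_y^\gamma$$
for some scalars $c_\gamma$. The first term lowers weights by $2e$, and every other term lowers them by $e+\gamma_n<2e$.

Also, $f_{p'}$ equals $f_{p'}(p)$ plus nonconstant monomials in $y$, and multiplying by such a monomial raises the weight. Thus
$$\Delta_{\kappa'}y^\beta=f_{p'}(p)\,g_{\xi'}(\xi,1)\,\partial_{y_n}^e y^\beta+\bigl(\text{terms of weight}>\nu(\beta)-2e\bigr).\tag{3}$$

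Suppose that $\alpha$ is active. Let $\psi_{\kappa,\alpha}$ read the coefficient of $y^\alpha/y_n^e$ in the first component. This monomial has weight $\nu(\alpha)-2e$. If $\nu(\beta)\ge\nu(\alpha)$, the remainder in (3) does not contribute to this coefficient, and the leading term can contribute only when $\beta=\alpha$. This proves (a). For $\beta=\alpha$ the coefficient is
$$f_{p'}(p)\,g_{\xi'}(\xi,1)\,\frac{\alpha_n!}{(\alpha_n-e)!}.$$
The last factor is nonzero because $q>D$. So (b) and (c) follow from (1).

If $\alpha$ is not active, let $\psi_{\kappa,\alpha}$ read the coefficient of $y^\alpha$ in the second component. Then $m(\kappa,\kappa';\alpha,\beta)$ is $1$ for $\beta=\alpha$ and $0$ otherwise, which gives (a) and (b). ∎

**Theorem 7.** *For every $L\ge1$ there is a $[T\times F,s]$ matrix PIR code of order $k$ over $\mathbb F_q$ with*
$$s\ge\sigma^{(2n-7)L},\qquad \sigma^{nL}\le F\le T\le\sigma^{(n+1)L},\qquad 1-\frac kF\le3\exp\Bigl(-\frac{L}{8n^2D^2}\Bigr).$$

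*Proof.* Greedily choose a set $\mathcal C$ of words of length $L$ over the labels, with pairwise Hamming distance at least $3L/n$. Each choice excludes at most $2^L\sigma^{(2n-1)\cdot3L/n}$ words. Since $\sigma^{3/n}\ge2$,
$$|\mathcal C|\ge\bigl(\sigma^{2n-7+3/n}/2\bigr)^L\ge\sigma^{(2n-7)L}.$$

Index the message symbols by $\mathcal C$. For $j=(j_1,\dots,j_L)\in\mathcal C$, put
$$A_j=\Lambda_{j_1}\otimes\cdots\otimes\Lambda_{j_L}.$$
Then $F=F_0^L$ and $T=(2F_0)^L$. The stated bounds on $F$ and $T$ follow from
$$F_0\ge(D/n)^n\ge\sigma^n,\qquad 2F_0\le2(D+1)^n\le2(n^3+1)^n\sigma^n\le\sigma^{n+1}.$$

Let $\bar\nu$ be the average weight on $\mathcal I$. For $\boldsymbol\alpha=(\alpha^1,\dots,\alpha^L)\in\mathcal I^L$, write $\nu(\boldsymbol\alpha)=\sum_t\nu(\alpha^t)$. Call $\boldsymbol\alpha$ *typical* if at most $2L/n$ of its entries are inactive and
$$|\nu(\boldsymbol\alpha)-L\bar\nu|<\frac{L}{2n}.$$
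Let $k$ be the number of typical tuples. By (2) and Hoeffding's inequality,
$$1-\frac kF\le\exp\Bigl(-\frac{2L}{n^2}\Bigr)+2\exp\Bigl(-\frac{L}{8n^2D^2}\Bigr),$$
which gives the last bound in the statement.

It remains to check the conditions of Lemma 5. Fix $i\in\mathcal C$. Let $\mathcal V_i$ be spanned by the vectors $\bigotimes_t v_{i_t,\beta^t}$ with $\boldsymbol\beta$ typical. Let the coordinates of $\Psi_i$ be the functionals $\bigotimes_t\psi_{i_t,\alpha^t}$ with $\boldsymbol\alpha$ typical. On $\mathcal V_i$, the map $\Psi_iA_j$ has a $k\times k$ matrix with entries
$$\prod_{t=1}^L m(i_t,j_t;\alpha^t,\beta^t).\tag{4}$$
Suppose that such an entry is nonzero. By Lemma 6(a), $\nu(\boldsymbol\alpha)-\nu(\boldsymbol\beta)$ is at least the number of positions $t$ with $\beta^t\ne\alpha^t$.

If $j\ne i$, there are at least $3L/n-2L/n=L/n$ positions at which $j_t\ne i_t$ and $\alpha^t$ is active. At each of them $\beta^t\ne\alpha^t$, by Lemma 6(c). Hence $\nu(\boldsymbol\alpha)-\nu(\boldsymbol\beta)\ge L/n$. This is impossible for two typical tuples, so $\Psi_iA_j$ vanishes on $\mathcal V_i$.

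If $j=i$, order the typical tuples by weight. The matrix (4) is then triangular, and its diagonal is nonzero by Lemma 6(b). So $\Psi_iA_i$ is injective on $\mathcal V_i$. ∎

We can now prove the main result.

**Theorem 8.** *For every $\epsilon>0$ there are $\delta>0$ and a prime $q$ such that the following holds for all sufficiently large $K$. For every $N\ge K$ and every $F\ge1$, there is a local linear caching scheme over $\mathbb F_q$ with subpacketization $F$, cache fraction at most $K^{-\delta}$, and rate*
$$R\le K^\epsilon\max\{1,\sqrt K/F\}.$$

*Proof.* We may assume that $\epsilon\le1/2$. Choose $n\ge4$ with $(n+1)/(2n-7)<1/2+\epsilon$, and let
$$L=\Bigl\lceil\frac{\log_\sigma K}{2n-7}\Bigr\rceil,\qquad \delta=\frac{1}{16\,n^2D^2(2n-7)\ln\sigma}.$$
For large $K$, Theorem 7 gives a $[T_*\times F_*,s]$ code with $s\ge K$ and
$$\sqrt K\le F_*\le T_*\le\sigma^{n+1}K^{(n+1)/(2n-7)}\le\tfrac12K^{1/2+\epsilon}.$$
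By Theorem 4, it yields a scheme for blocks of $F_*$ symbols with cache fraction $\mu_*\le3K^{-2\delta}$.

Suppose first that $F\le F_*$. Pack $c=\lfloor F_*/F\rfloor$ files into each block, padding with zeros. We have $c\ge F_*/(2F)$ and $c\le K\le N$, so the blocks have total length at most $(2N/c)F_*\le4NF$. Each user requests the block that contains its file. The cache fraction is at most $4\mu_*$, and the rate is $T_*/F\le K^{1/2+\epsilon}/F$.

If $F>F_*$, cut each file into $\lceil F/F_*\rceil\le2F/F_*$ blocks and run the scheme on each block position separately. The cache fraction is at most $2\mu_*$, and the rate is at most $2T_*/F_*\le K^\epsilon$.

Both schemes are local, and $4\mu_*\le K^{-\delta}$ for large $K$. ∎

Nothing is hidden in the packet size, since $q$ depends only on $\epsilon$. Treating each bit of a binary file as an element of $\mathbb F_q$ enlarges the caches and the broadcast by a constant factor. So files of $\lceil\sqrt K\rceil$ *bits* already allow rate $K^\epsilon$.

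### B. The Slab Construction

We turn to constant rate. Fix integers $a,b$ with $1\le a\le b-2$, and a field $\mathbb F$ with at least $b$ elements. Let $(\gamma_{c,r})$, for $0\le c<b-a$ and $0\le r<a$, be a Cauchy matrix over $\mathbb F$. Every square submatrix of a Cauchy matrix is invertible.

Given $s\ge2$, put $\ell=\lceil16b^2\ln s\rceil$. There are vectors $h_1,\dots,h_s\in\{\pm1\}^\ell$ with
$$|\langle h_i,h_j\rangle|\le\frac{\ell}{2b}\qquad(i\ne j).\tag{5}$$
Indeed, by Hoeffding's inequality a random pair violates (5) with probability at most $2/s^2$, and there are fewer than $s^2/2$ pairs.

Let $\Gamma=\mathbb Z_{b\ell}^{\,\ell}$. We view a vector $P$ of length $F=a|\Gamma|$ as $a$ functions $P_0,\dots,P_{a-1}$ on $\Gamma$. Define $A_jP$, of length $T=(b-a)|\Gamma|$, by
$$(A_jP)_c(w)=\sum_{r=0}^{a-1}\gamma_{c,r}\,P_r\bigl(w+(a+c-r)h_j\bigr),\qquad 0\le c<b-a,\quad w\in\Gamma .$$

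**Theorem 9.** *These matrices form a matrix PIR code of order $k=\bigl(1-\frac{a+1}{b}\bigr)F$. Consequently, for all fixed $\mu\in(0,1)$ and $\epsilon>0$, and every $N$, there is a local linear caching scheme with cache fraction at most $\mu$ and*
$$R\le\frac{1-\mu}{\mu}+\epsilon,\qquad F=K^{O(\log\log K)}.$$

*Proof.* Fix $i$, and define the *level* of $w\in\Gamma$ as $\langle w,h_i\rangle \bmod b\ell$. All levels contain the same number of points. Let $Z_i$ consist of the points whose level is congruent to an integer in $[-\ell/2,\ a\ell+\ell/2)$. Then $|Z_i|=\frac{a+1}{b}|\Gamma|$.

Let $\mathcal V_i$ consist of the vectors $P$ all of whose components vanish on $Z_i$. Its dimension is $k$. Let $\Psi_i$ keep the output coordinates $(c,w)$ for which the level of $w$ lies in $[0,a\ell)$.

The multipliers $a+c-r$ lie between $1$ and $b-1$. For $j\ne i$, inequality (5) shows that adding $(a+c-r)h_j$ changes the level by less than $\ell/2$. So $\Psi_iA_jP$ involves only values of $P$ on $Z_i$, and it vanishes for $P\in\mathcal V_i$.

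Now suppose that $P\in\mathcal V_i$ and $\Psi_iA_iP=0$. Fix a point $w_0$ with level in $[0,\ell)$, and write $w_t=w_0+th_i$. The level of $w_t$ lies in $[t\ell,(t+1)\ell)$ modulo $b\ell$. Hence
$$P_r(w_t)=0\qquad\text{for }0\le t<a\text{ and for }b\le t<a+b.\tag{6}$$

For $0\le x\le b-2$, let
$$J_x=\{r:\ 0\le r<a,\ \ 0\le x-r<b-a\}.$$
For $t\in J_x$, the coordinate $(x-t,w_t)$ is kept by $\Psi_i$. By (6), its vanishing reads
$$\sum_{r\in J_x}\gamma_{x-t,r}\,P_r(w_{a+x-r})=0 .$$
As $t$ ranges over $J_x$, this is a square system whose matrix is a submatrix of the Cauchy matrix. Thus $P_r(w_{a+x-r})=0$ for all $r\in J_x$.

Every pair $(r,t)$ with $0\le r<a\le t<b$ is covered by taking $x=t-a+r$. Every point of $\Gamma$ equals $w_t$ for some choice of $w_0$ and some $0\le t<b$. Together with (6), this gives $P=0$, so Lemma 5 applies.

For the second claim, take $s=K$ and $a=\lfloor\mu b\rfloor-1$ in Theorem 4. The cache fraction is $(a+1)/b\le\mu$. The rate $(b-a)/a$ tends to $(1-\mu)/\mu$ as $b\to\infty$, so a constant $b$ suffices. Finally, $F=a(b\ell)^\ell$ with $\ell=O(\log K)$. ∎

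## V. Optimal Rate for a Given Subpacketization

We first show that the exponent $1/2$ in Theorem 8 cannot be improved by a local linear scheme.

**Theorem 10.** *Every local linear scheme, over any field, satisfies*
$$(RF)^2\ \ge\ K\Bigl(1-\mu-\frac RN\Bigr).$$

*Proof.* Put $T=RF$. We may assume that $(1-\mu)NF>T$, since otherwise the claim is trivial. Let $U_i\subseteq\mathbb F^{NF}$ be the kernel of the cache map of user $i$, so that $\dim U_i\ge(1-\mu)NF$. By locality,
$$B_{i,d_i}Y_{\mathbf d}W=W_{d_i}\qquad\text{for all }W\in U_i.\tag{7}$$

We choose requests $a_1,\dots,a_K$ one at a time. They define spaces of matrices
$$\Omega_0=\mathbb F^{T\times NF},\qquad \Omega_i=\{Y\in\Omega_{i-1}:\ B_{i,a_i}Y\text{ vanishes on }U_i\}.$$
We claim that $a_i$ can be chosen so that
$$\dim\Omega_{i-1}-\dim\Omega_i\ \ge\ \frac{(1-\mu)NF-T}{T}.\tag{8}$$

For $a\in[N]$, let $Y^{(a)}$ be the broadcast matrix for the requests $(a_1,\dots,a_{i-1},a,1,\dots,1)$. Applying (7) to the first $i-1$ users shows that $Y^{(a)}-Y^{(1)}\in\Omega_{i-1}$.

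Among the rows of $B_{i,1},\dots,B_{i,N}$, pick a basis $b_1,\dots,b_t$ of their span. Then $t\le T$. Define subspaces of the dual of $U_i$ by
$$E_l=\{(b_lY)|_{U_i}:\ Y\in\Omega_{i-1}\},\qquad l\in[t].$$

By (7), each coordinate of $W_a$, viewed as a functional on $U_i$, has the form
$$bY^{(a)}=b\,(Y^{(a)}-Y^{(1)})+bY^{(1)}$$
for a row $b$ of $B_{i,a}$. It therefore lies in the sum of $E_1,\dots,E_t$ and the restricted row space of $Y^{(1)}$. The coordinate functionals span the dual of $U_i$, so
$$\sum_l\dim E_l\ge(1-\mu)NF-T .$$

Take $l$ with $\dim E_l$ largest, and choose $a_i$ so that $b_l$ is a row of $B_{i,a_i}$. Then $\Omega_i$ lies in the kernel of the surjection $\Omega_{i-1}\to E_l$, which proves (8).

Summing (8) over $i$ gives $TNF\ge K\bigl((1-\mu)NF-T\bigr)/T$. This rearranges to the claim. ∎

**Corollary 11.** *Fix $\mu\in(0,1)$. Uniformly in $N\ge K$ and $F\ge1$, the least rate of a local linear scheme over a finite field is*
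$$K^{o(1)}\max\{1,\sqrt K/F\}.$$

*Proof.* The upper bound is Theorem 8. One cache and $N$ broadcasts determine the library, so $R\ge1-\mu$. If $R\le(1-\mu)K/2$, Theorem 10 gives $RF\ge\sqrt{(1-\mu)K/2}$. Otherwise $RF\ge(1-\mu)K/2$. ∎

For comparison, we record the elementary bound for caches that hold copies of packets. It allows any delivery, linear or not.

**Theorem 12.** *Suppose that every cache consists of uncoded packets.*

(a) *If $N\ge K$ and each user stores the same positions of every file, then $RF\ge(1-\mu)K$.*

(b) *For any uncoded placement, if $0<\eta<1$ and $N\ge K2^{KF}/\eta$, then $RF\ge\bigl(1-\frac{\mu}{1-\eta}\bigr)K$.*

*Proof.* For (a), averaging gives a position that is missing from at least $(1-\mu)K$ caches. Let these users request distinct files. Fix the whole library except that position in those files. Their caches are now constant, so the broadcast determines at least $(1-\mu)K$ free symbols.

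For (b), group the files by which users store which of their positions. There are at most $2^{KF}$ groups, so the groups with at least $K$ files contain at least $(1-\eta)N$ files in total. In one such group, the cached fraction averaged over the users is at most $\mu/(1-\eta)$. Apply the argument of (a) to that group. ∎

Table I summarizes the results for a fixed cache fraction.

**Table I. Rate and subpacketization.**

| Scheme | Caches | Rate | Subpacketization |
|---|---|---|---|
| [10] | uncoded | below $(1-\mu)/\mu$ | $2^{\Theta(K)}$ |
| [11] | uncoded | $O(1)$ | exponential in a power of $K$ |
| Theorem 9 | uncoded | $(1-\mu)/\mu+\epsilon$ | $K^{O(\log\log K)}$ |
| [13] | uncoded | $K^\epsilon$ | $K$ |
| Theorem 8 | coded | $K^\epsilon$ | $\lceil\sqrt K\rceil$ |

## VI. Conditional Disclosure of Secrets

Matrix PIR codes also apply to conditional disclosure of secrets [7]. Alice holds $x$ and Bob holds $i\in[s]$. They share a secret and some randomness, and each sends one message to a referee who knows $x$ and $i$. The referee must learn the secret if a fixed predicate $\pi(x,i)$ equals $1$, and must learn nothing about it otherwise.

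Applebaum and Arkis [2] showed that a constant number of bits per secret bit suffices for every predicate, provided that the length of the secret is exponential in the size of the domain. Quasi-polynomial length is enough. The masking in the proof follows the conversion of PIR into conditional disclosure in [9].

**Theorem 13.** *For every $\epsilon>0$, every such predicate has a perfectly correct and perfectly private protocol for secrets of some length $s^{O(\log\log s)}$, in which the total communication is at most $5+\epsilon$ times the length of the secret.*

*Proof.* The construction in Theorem 9, with $\mu=1/2$ and a field of constant size and characteristic two, gives a code with $k\ge F/2$ and $T\le(1+\epsilon/2)F$. Let the secret be $\tau\in\mathbb F^k$, and let $\rho\in\mathbb F^F$ and $\rho'\in\mathbb F^T$ be independent and uniform. Alice forms $\mathbf u=(\pi(x,j))_{j\in[s]}$. The messages are
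$$m_1=A(\mathbf u)\rho+\rho'\ \text{ from Alice},\qquad m_2=\rho+V_i\tau,\quad m_3=B_i\rho'\ \text{ from Bob}.$$
They satisfy
$$m_3-B_im_1+B_iA(\mathbf u)m_2=u_i\tau .$$

If $u_i=1$, this reveals $\tau$. If $u_i=0$, then $m_3$ is a function of $(m_1,m_2)$, and this pair is uniform for every $\tau$. The communication is $T+F+k\le(5+\epsilon)k$ symbols. ∎

## VII. Conclusions and Open Problems

Matrix PIR codes give caching schemes that break the barrier of one broadcast packet per user. For local linear schemes, the tradeoff between rate and subpacketization is now determined up to a factor $K^{o(1)}$. Two questions remain.

**Question 1.** Can constant rate be achieved with polynomial subpacketization for every fixed cache fraction? Theorem 9 misses this by a factor $\log\log K$ in the exponent.

**Question 2.** Can a nonlinear scheme, or a linear scheme that is not local, achieve $RF\le K^{1/2-\Omega(1)}$ for a fixed cache fraction and $N\ge K$?

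## References

[1] N. Alon, A. Moitra, and B. Sudakov, "Nearly complete graphs decomposable into large induced matchings and their applications," *STOC*, 2012.

[2] B. Applebaum and B. Arkis, "On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate," *TCC*, 2018.

[3] Z. Chen, P. Fan, and K. B. Letaief, "Fundamental limits of caching: Improved bounds for users with small buffers," *IET Communications*, 2016.

[4] M. Cheng, J. Li, X. Tang, and R. Wei, "Linear coded caching scheme for centralized networks," *IEEE Trans. Inf. Theory*, 2021.

[5] A. Fazeli, A. Vardy, and E. Yaakobi, "PIR with low storage overhead: Coding instead of replication," arXiv:1505.06241, 2015.

[6] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, and A. Samorodnitsky, "Monotonicity testing over general poset domains," *STOC*, 2002.

[7] Y. Gertner, Y. Ishai, E. Kushilevitz, and T. Malkin, "Protecting data privacy in private information retrieval schemes," *J. Comput. Syst. Sci.*, 2000.

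[8] A. Goel, M. Kapralov, and S. Khanna, "On the communication and streaming complexity of maximum bipartite matching," *SODA*, 2012.

[9] T. Liu, V. Vaikuntanathan, and H. Wee, "Conditional disclosure of secrets via non-linear reconstruction," *CRYPTO*, 2017.

[10] M. A. Maddah-Ali and U. Niesen, "Fundamental limits of caching," *IEEE Trans. Inf. Theory*, 2014.

[11] C. Shangguan, Y. Zhang, and G. Ge, "Centralized coded caching schemes: A hypergraph theoretical approach," *IEEE Trans. Inf. Theory*, 2018.

[12] K. Shanmugam, M. Ji, A. M. Tulino, J. Llorca, and A. G. Dimakis, "Finite-length analysis of caching-aided coded multicasting," *IEEE Trans. Inf. Theory*, 2016.

[13] K. Shanmugam, A. M. Tulino, and A. G. Dimakis, "Coded caching with linear subpacketization is possible using Ruzsa–Szemerédi graphs," *ISIT*, 2017.

[14] V. Strassen, "Relative bilinear complexity and matrix multiplication," *J. Reine Angew. Math.*, 1987.

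[15] C. Tian and J. Chen, "Caching and delivery via interference elimination," *IEEE Trans. Inf. Theory*, 2018.

[16] K. Wan, D. Tuninetti, and P. Piantanida, "On the optimality of uncoded cache placement," *ITW*, 2016.

[17] Q. Yan, M. Cheng, X. Tang, and Q. Chen, "On the placement delivery array design for centralized coded caching scheme," *IEEE Trans. Inf. Theory*, 2017.

[18] Q. Yu, M. A. Maddah-Ali, and A. S. Avestimehr, "The exact rate-memory tradeoff for caching with uncoded prefetching," *IEEE Trans. Inf. Theory*, 2018.
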